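\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}

\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathbf{T}}\newcommand{\MM}{\mathbf{M}}\newcommand{\DD}{\mathbf{D}}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}\newcommand{\Cp}{\CC_p}
\newcommand{\Ql}{\QQ_\ell}\newcommand{\Zl}{\ZZ_\ell}\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Af}{\mathbf{A}_{\mathrm f}}\newcommand{\bt}{\mathbf{t}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ul}{\underline}\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\oc}{\omega_{\mathrm{cusp}}}
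\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\HT}{HT}\DeclareMathOperator{\per}{per}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ltheorem}{Theorem}\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Abelian surfaces of analytic rank zero}
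\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that a modular abelian surface $A/\QQ$ with trivial geometric endomorphism ring and $L(A,1)\ne0$ has finitely many rational points. The same holds for modular elliptic curves over imaginary quadratic fields which are neither CM nor $\QQ$-curves. The main step is an explicit reciprocity law for the $\GSp_4$ Euler system in singular weight.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview of the results}

The Birch--Swinnerton-Dyer conjecture predicts that an abelian variety whose $L$-function is non-zero at $s=1$ has finitely many rational points. For elliptic curves over $\QQ$ this is a theorem of Kolyvagin, and Kato \cite{Kato} gave a second proof using Siegel units. Loeffler, Skinner and Zerbes extended Kato's construction to $\GSp_4$ \cite{LSZa} and to $\mathrm{GU}(2,1)$ \cite{LSZb}. The abelian varieties belonging to these groups have repeated Hodge--Tate weights, so the Euler systems reach them only by $p$-adic interpolation. The difficulty is to show that the interpolated classes still detect the complex $L$-value. In this paper we do so for $\GSp_4$.

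\begin{ltheorem}
Let $A/\QQ$ be a modular abelian surface with $\End(A_{\Qb})=\ZZ$. If $L(A,1)\ne0$, then $A(\QQ)$ is finite, and the $p$-primary part of the Tate--Shafarevich group of $A$ is finite for a set of primes $p$ of density one.
\end{ltheorem}

\begin{ltheorem}
Let $E$ be a modular elliptic curve over an imaginary quadratic field $\mathcal K$, without complex multiplication and not geometrically isogenous to its Galois conjugate. If $L(E/\mathcal K,1)\ne0$, then $E(\mathcal K)$ is finite, and the $p$-primary part of its Tate--Shafarevich group is finite for a set of primes $p$ of density one.
\end{ltheorem}

The primes in question are described in Definition \ref{def:adm}. Boxer, Calegari, Gee and Pilloni \cite{BCGP25} have proved modularity for a positive proportion of abelian surfaces. Caraiani and Newton \cite{CN} have proved it for all elliptic curves over many imaginary quadratic fields, including $\QQ(i)$ and $\QQ(\sqrt{-3})$, and the preprint \cite{OAI} announces it over every such field.

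The closest earlier result is due to Loeffler and Zerbes \cite{LZ21}. They obtain the same finiteness statements, and a divisibility in the Iwasawa main conjecture, under the hypothesis that the automorphic representation is \emph{deformable} at $p$. This is a conjectural smoothness property of the eigenvariety, which they use to specialise their regular-weight reciprocity law \cite{LZ20} along a Hida family. (They also assume that an odd twist of the $L$-value is non-zero. This has since been proved by Radziwi\l\l\ and Yang \cite{RY}.) We need no hypothesis on the eigenvariety, and we do not use the regular-weight reciprocity law.

Our proof has two new ingredients. The first is a reciprocity law proved directly in the singular weight. Let $M$ be the ordinary \'etale cohomology of the Siegel threefold in the weight of $A$, with coefficients in a $p$-adic field $L$. A test datum $\phi$ determines a Galois cohomology class $z(\phi)$ with values in $M$. It also determines a period $\per(\phi,\eta)$, which is the integral of a coherent $H^2$ class $\eta$ against two Eisenstein series of weight one.

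\begin{ltheorem}
Let $\eta$ be an ordinary eigenclass associated to $A$. There is a $G_{\Qp}$-equivariant linear map $\Phi_\eta:M\to\Cp\otimes L$ such that, for every test datum $\phi$,
\[ \Phi_\eta\big(\loc_p z(\phi)\big)=\per(\phi,\eta)\cdot\log\cyc. \]
\end{ltheorem}

The precise statement is Theorem \ref{thm:erl}. We construct $\Phi_\eta$ by multiplying a \v{C}ech cocycle for $\eta$ by the logarithm of a Hodge--Tate period. The behaviour of the Sen operator in singular weight, discovered by Pan \cite{Pan} and developed in \cite{BCGP25}, suggested that such a construction should exist. On modular curves, direct computations of dual exponentials go back to Kato; see also \cite{BSV}.

The second ingredient deals with the possibility that $M$ is not a semisimple Hecke module. In that case $\Phi_\eta$ need not factor through an eigenspace. We get around this using the theorem of Mazur and Rubin that there are no non-zero Kolyvagin systems of core rank zero. This step requires norm relations which hold \emph{before} projecting to an eigenspace, of the kind introduced for $\mathrm{GU}(2,1)$ in \cite{LSZb}.

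\subsection{Outline of the paper}

Sections \ref{s:groups} and \ref{s:shim} fix notation and describe the ordinary cohomology. There we use the vanishing theorem of Yang--Zhu \cite{YZ} and, like \cite{LZ21,BCGP25}, consequences of Arthur's classification for $\GSp_4$. In Sections \ref{s:classes} and \ref{s:norm} we recall the classes of \cite{LSZa} and give short proofs of their norm relations. Section \ref{s:zeta} shows that a suitable period is non-zero. The new arguments are in Section \ref{s:erl}, which proves Theorem C, and Section \ref{s:sel}, which bounds the Selmer group.

\section{The groups $G$ and $H$}\label{s:groups}

\subsection{Groups and Hecke polynomials}

Let $W=\ZZ^4$, with symplectic basis $e_1,e_2,f_1,f_2$, and let $G=\GSp(W)$, with multiplier $\nu$. The stabiliser of the two planes $W_i=\langle e_i,f_i\rangle$ is $H=\GL_2\times_{\GL_1}\GL_2$. For symmetric $2\times2$ matrices $b,z$, and $\gamma\in\GL_2$, we put
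\[ n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad \bar n(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad m(\gamma)=\begin{pmatrix}\gamma&0\\0&{}^t\gamma^{-1}\end{pmatrix},\quad \tau=\diag(1,1,p,p).\]

Let $Q_\ell(X)=X^4-[\diag(1,1,\ell,\ell)]X^3+\cdots$ be the usual polynomial over the integral spherical Hecke algebra at $\ell$. On an unramified representation with spin Satake parameters $a_1,\dots,a_4$, it acts as $\prod(X-\ell^{3/2}a_i)$. The coefficient of $X^{4-i}$ is supported where $\nu$ has valuation $i$. On the Siegel-parahoric invariants of an unramified principal series, the double cosets of $\diag(1,1,\ell,\ell)$ and $\diag(\ell,\ell,1,1)$ both have characteristic polynomial $Q_\ell$; see \cite[\S3.5]{LSZa}.

Frobenius elements are arithmetic, and $\cyc$ has Hodge--Tate weight $1$.

\subsection{Modular abelian surfaces}

\begin{definition}
An abelian surface $A/\QQ$ is \emph{modular} if there is a cuspidal representation $\Pi$ of $\GL_4/\QQ$ of symplectic type with the following properties: $L(\Pi_\ell,s-\frac12)=L_\ell(A,s)$ for almost all $\ell$, and the parameter of $\Pi_\infty$ is the sum of two copies of that of the weight $2$ discrete series. A prime is \emph{good} if $A$ and $\Pi$ are unramified there and their local factors agree.
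\end{definition}

Such a $\Pi$ is the transfer of a globally generic cuspidal representation $\pi$ of $G$ with trivial central character \cite[Theorem 12.1]{GT}. The component $\pi_\infty$ is a limit of discrete series. We have $L(A,1)\ne0$ if and only if $L(\Pi,\frac12)\ne0$.

If $E$ is as in Theorem B, then its Weil restriction to $\QQ$ is modular, by automorphic induction. It has the same $L$-function, rational points and Tate--Shafarevich group as $E$.

\begin{definition}\label{def:adm}
A good prime $p\ge5$, prime to the degree of some polarisation of $A$, is \emph{admissible} if:
\begin{enumerate}[(i)]
\item $A[p]$ is absolutely irreducible, and the image of $G_\QQ$ acting on $T_pA$ contains a conjugate of $H(\Zp)$;
\item $A$ is ordinary at $p$, and if $\alpha,\beta$ are the unit roots of Frobenius, then $1,\alpha,\beta$ have distinct reductions.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:dens}
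For the surfaces occurring in Theorems A and B, the admissible primes have density one.
\end{lemma}

\begin{proof}
Condition (i) holds for large $p$ by Serre's open image theorems \cite{Ser72,Ser86}, together with Faltings' isogeny theorem. Write the Frobenius polynomial as $X^4-s_1X^3+s_2X^2-ps_1X+p^2$. Condition (ii) says that $s_2$, $s_1^2-4s_2$ and $1-s_1+s_2$ are prime to $p$. These integers are $O(p)$. So if (ii) fails, one of them equals $k\nu(\Frob_p)$, with $k$ in a fixed finite set.

The $2$-adic algebraic monodromy group is $G$ or the normaliser of $H$. On $G$ and on $H$, the functions $s_1,s_2,\nu$ are algebraically independent. On the other component of the normaliser, $s_1=0$ and $s_2,\nu$ are independent. So none of our equations holds identically on a component, and the lemma follows from the Chebotarev density theorem.
\end{proof}

Theorems A and B therefore follow from the next statement, which is equivalent to the finiteness of the $p^\infty$-Selmer group.

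\begin{theorem}\label{thm:main}
If $A$ is modular, $p$ is admissible and $L(A,1)\ne0$, then $H^1_{\mathrm f}(\QQ,V_pA)=0$.
\end{theorem}

From now on we fix a modular $A$, an admissible $p$, and an isomorphism $\CC\cong\Qb_p$. Let $L/\Qp$ be a sufficiently large finite extension and put $V=V_pA\otimes L$. There are $G_{\Qp}$-stable subspaces
\[ V^{++}\subset V^+\subset V \]
of dimensions $2$ and $3$, such that $V/V^+$ and $V^+/V^{++}$ are unramified, with Frobenius acting as $\alpha$ and $\beta$ respectively. The Hodge--Tate weights of $V^{++}$ are $1,1$. By (ii), the unramified character $\bar\alpha$ occurs exactly once in $A[p]|_{G_{\Qp}}$, and the trivial and cyclotomic characters do not occur. By (i), the image of $G_{\QQ^{\mathrm{ab}}}$ contains $\SL_2(\Zp)^2$, and in particular it contains $-1$.

\section{Shimura varieties}\label{s:shim}

\subsection{The varieties and their components}\label{ss:comp}

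For neat $K\subset G(\Af)$, let $Y(K)/\QQ$ be the Siegel threefold. It classifies polarised abelian surfaces $\cA$ up to isogeny, with a $K$-orbit of similitudes $\psi:W\otimes\Af\to V_{\mathrm f}\cA$. An element $g$ acts on cohomology by pullback along $\psi\mapsto\psi g$. The representations $W$ and $\nu$ give the local systems $V_p\cA$ and $\Qp(1)$.

Let $X(K)$ be the minimal compactification. The line bundle $\omega=\det\omega_{\cA^\vee}$ extends to it, and we write $\oc$ for the subsheaf of sections vanishing on the boundary. We define $Y_H(J)\subset X_H(J)$ similarly. If $J$ is a principal congruence subgroup, then $X_H(J)$ is a union of components of a product of two modular curves. For $J\subset H\cap g^{-1}Kg$ there is a finite map
\[ \iota_g:Y_H(J)\to Y(K),\qquad (E_1,E_2,\psi)\mapsto(E_1\times E_2,\psi g^{-1}),\]
which extends to the minimal compactifications.

Fix a finite set of primes $S\not\ni p$, containing $2$, $3$, the primes which are not good, and an auxiliary good prime $c\ge5$. From now on
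\[ K=K_S\,K_p\prod_{\ell\notin S\cup\{p\}}G(\Zl),\qquad Y=Y(K),\qquad X=X(K).\]
Here $K_S$ is contained in a principal congruence subgroup of level at least $3$ and has the factor $G(\ZZ_c)$ at $c$. The group $K_p\subset G(\Zp)$ consists of the matrices whose lower left block is $0$ modulo $p^2$.

Let $F/\QQ$ be finite abelian and unramified at $S$, and let $K[F]$ be the kernel of the map $K\to\Gal(F/\QQ)$ induced by $\nu$. The Weil pairing identifies $Y(K[F])$ with $Y_F$. An element of $G(\Ql)$ of multiplier $\ell^i$ acts on $F$ as $\sigma_\ell^{-i}$. Here $\sigma_\ell$ fixes the roots of unity of $\ell$-power order, and raises those of order prime to $\ell$ to the $\ell$-th power.

\begin{definition}
Let $\TT$ be the $\cO_L$-algebra generated by $U=[K_p\tau K_p]$ and the spherical Hecke algebras outside $S\cup\{p\}$. Let $\theta:\TT\to\cO_L$ send $U$ to $\alpha$, and a spherical operator $T$ to the eigenvalue of its transpose $T^t$ on $\pi_{\mathrm f}\otimes|\nu|^{-1}$. Let $\fp=\ker\theta$, and let $\fm$ be the maximal ideal containing $\fp$.
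\end{definition}

Thus $\theta(Q_\ell)=\det(X-\Frob_\ell\mid V)$.

\subsection{Coefficients}

Put $w_z=\bar n(z)(e_1\wedge e_2)$ and
\[ \cC=\{a\,w_z: a\in\Zp^\times,\ z\in p^2\Sym_2(\Zp)\}\subset\textstyle\bigwedge^2W_{\Zp}.\]
The group $K_p$ acts transitively on $\cC$, and $\tau w_z=w_{pz}$. Let $\DD$ be the module of $\cO_L$-valued measures on $\cC$. For $n\ge2$, let $Y_n\to Y$ be the covering defined by the stabiliser $K_{p,n}$ of $w_0$ modulo $p^n$. For a field $k\supset\QQ$ we set
\[ H^i(Y_k,\DD(3))=\varprojlim_nH^i_{\text{\'et}}\big(Y_{n,k},\cO_L/p^n(3)\big).\]
This is a module over $\TT$, and over $\Lambda=\cO_L[[\Zp^\times]]$ acting by scaling on $\cC$. We define
\[ M_n=H^3\big(Y_{n,\Qb},\cO_L(3)\big)_\fm,\qquad \MM=\varprojlim_n M_n,\qquad M=\MM\otimes_\Lambda L,\]
where $\Lambda\to L$ sends $[a]$ to $a^{-1}$. The characters $a^j$ with $j\ge0$ correspond to Siegel forms of weight $j+3$, so $M$ corresponds to weight $2$.

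\subsection{Ordinary cohomology}

We use the following two results.

\begin{theorem}[{\cite[Theorem 1.5]{YZ}}]\label{thm:yz}
Let $p\ge5$, and let $\ell\ne2,p$ be a prime at which the level is hyperspecial. Take a mod $p$ Satake parameter at $\ell$ on which no root takes the value $\ell$. After localising at it, the mod $p$ cohomology of the Siegel threefold vanishes in degrees $<3$, and its compactly supported cohomology vanishes in degrees $>3$.
\end{theorem}

\begin{theorem}[{\cite{Wei}, \cite{Mok}; see \cite[\S2.7]{BCGP21}, \cite[\S10.1]{LSZa}}]\label{thm:gal}
Let $\sigma$ be a cuspidal representation of $G$, cohomological with trivial coefficients, whose Galois representation is irreducible. The $\sigma_{\mathrm f}$-isotypic part of $\varinjlim H^3(Y(K')_{\Qb},\Qb_p(3))$ is $\sigma_{\mathrm f}\otimes\rho_\sigma$ with $\dim\rho_\sigma=4$. At unramified $\ell$, Frobenius has characteristic polynomial $Q_\ell$ on $\rho_\sigma$. At $p$, the representation $\rho_\sigma$ is de Rham of weights $0,1,2,3$, and its semisimplified Weil--Deligne representation is given by the local Langlands correspondence, in the same normalisation.
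\end{theorem}

\begin{proposition}\label{prop:M}\
\begin{enumerate}[(i)]
\item The $\fm$-localised cohomology of $Y_{n,\Qb}$ is concentrated in degree $3$ and free over $\cO_L$. The space $M$ is finite-dimensional.
\item Every $\TT[G_\QQ]$-subquotient of $M$ killed by $\fp$ is a direct sum of copies of $V$.
\item There is a saturated $\TT[G_{\Qp}]$-submodule $M_n^+\subset M_n$ such that $M_n/M_n^+$ is unramified with all residual constituents equal to $\bar\alpha$, while $\bar\alpha$ is not a residual constituent of $M_n^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Choose $\ell$ such that $\Frob_\ell$ acts on $A[p]$ as the scalar $2$. All roots then take the value $1$, while $\ell\equiv4\not\equiv1\pmod p$, so Theorem \ref{thm:yz} applies. The eigensystems in the cohomology of the Borel--Serre boundary come from proper Levi subgroups, so their residual Galois representations are reducible. Hence ordinary and compactly supported cohomology agree at $\fm$, which gives the first claim. Since $U$ is invertible on $\MM$, Hida's finiteness theorem (see \cite{TU}) shows that $\MM$ is finitely generated over $\Lambda$.

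(ii) By Theorem \ref{thm:gal}, $M_n\otimes\Qb_p$ is a direct sum of representations $\rho_\sigma$ lifting $A[p]$. Let $\TT_n$ be the image of the spherical Hecke algebras in $\End(M_n)$. By Carayol's theorem \cite{Car}, the image of $\TT_n[G_\QQ]$ is the algebra of $4\times4$ matrices over $\TT_n$. The same holds in the limit over $n$. So a subquotient killed by $\fp$ is a module over $\End_L(V)$.

(iii) Suppose $\sigma$ contributes to $M_n$. Then $U$ has an eigenvalue $a\equiv\alpha$ on the $K_{p,n}$-invariants of $\sigma_p$. An eigenvector has non-zero image in the Siegel Jacquet module. The torus $\diag(1,1,x,x)$ acts on this image by an unramified character, because it meets $K_{p,n}$ in $\Zp^\times$. So the parameter of $\sigma_p$ has an unramified constituent, and $a$ is an eigenvalue of $\varphi$ on $\mathbf D_{\mathrm{st}}(\rho_\sigma^*)$.

All slopes of this module are $\ge0$ and $a$ is a unit. So an eigenline is killed by monodromy and is weakly admissible. Thus $\rho_\sigma$ has an unramified quotient of rank one, on which Frobenius acts as $a$. We take $M_n^+$ to be the kernel of the projection to these quotients. The assertions about constituents hold because $\bar\alpha$ has multiplicity one in $A[p]$.
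\end{proof}

The description in (iii) shows that the $M_n^+$ are compatible as $n$ varies. They induce a subspace $N^+\subset N$ for each Galois subquotient $N$ of $M$. The functor $N\mapsto N^+$ is exact, and for $N=V$ it gives the subspace $V^+$ defined above.

By the Hochschild--Serre spectral sequence, $H^4(Y_{n,k},\cO_L/p^n(3))$ is killed by a power of an ideal of finite index in $\TT$. So we can choose $T_n\in\TT$ which acts as the projector to the $\fm$-localisation at all levels up to $n$, and satisfies $\theta(T_n)\equiv1\pmod{p^n}$. Writing $e=\lim T_n$, part (i) gives
\begin{equation}\label{eq:e}
e\,H^4(Y_k,\DD(3))=H^1(k,\MM).
\end{equation}

\section{Construction of the classes}\label{s:classes}

\subsection{Eisenstein classes}

By a \emph{box} we mean a coset $B$ of a lattice in $\Af^2$, with $B_c=\ZZ_c^2$ and $0\notin B_p$. On a modular curve whose level stabilises $B$, the lattice determines an elliptic curve in the universal isogeny class, and $B$ determines a non-zero torsion point on it. Evaluating Kato's function ${}_c\theta$ \cite[\S1]{Kato} at this point gives a Siegel unit $g_B$. Evaluating its logarithmic derivative along the elliptic curve gives a weight one Eisenstein series $E_B$. We regard $E_B$ as a section of $\omega^{-1}\otimes\Omega^1(\text{cusps})$, by the Kodaira--Spencer isomorphism.

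Both constructions are equivariant away from $c$. They satisfy the distribution relation when $B$ is subdivided, because ${}_c\theta$ is compatible with norms. Subdividing $B_p$ and taking Kummer classes, we obtain a class $\cE_B$ in $H^1$ of the modular curve, with coefficients in the $\Zp(1)$-valued measures on $B_p$.

\subsection{Test data}

We use the formalism of \cite[\S3]{LSZb}, expressed through functions on a $G$-variety as in \cite{CFL}. Let $\cX=(G/H)\times W$. Its points are triples $(P_1,P_2,v)$, consisting of an orthogonal decomposition of $W$ into two planes and a vector $v=v_1+v_2$ with $v_i\in P_i$. Put $\phi^\circ_\ell=\ch(\cX(\Zl))$.

\begin{definition}
A \emph{test datum over $F$} is a $K[F]$-invariant $L$-valued Schwartz function on $\cX(\Af)$, which has the factor $\phi_c^\circ$ at $c$ and is supported on points with $v_{1,p}\wedge v_{2,p}\in\cC$.
\end{definition}

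The base extension to $F$ of a Hecke correspondence on $Y$ is a sum of Hecke correspondences of level $K[F]$. In this way $\TT$ acts on test data over $F$.

Take $g\in G(\Af)$ with $g_c=1$, and boxes $B_i\subset W_i\otimes\Af$ with $g_p(B_{1,p}\wedge B_{2,p})\subset\cC$. Take an open subgroup $J$ of $J_g=H\cap g^{-1}K[F]g$ which stabilises both boxes. The associated \emph{basic} datum $\phi$ is supported over the $K[F]$-orbit of $gH$, and its restriction to the fibre over $gH$ is $\sum_{h\in J_g/J}\ch(gh(B_1+B_2))$. We set
\[ \bz(\phi)=\iota_{g*}(\cE_{B_1}\cup\cE_{B_2})\in H^4(Y_F,\DD(3)),\]
where measures are pushed forward along $(v_1,v_2)\mapsto g_p(v_1\wedge v_2)$. If $J$ is a principal congruence subgroup and $\eta\in H^2(X,\oc)\otimes L$, we also set
\[ \per(\phi,\eta)=\tr_{X_H(J)/F}\big(\iota_g^*\eta\cup(E_{B_1}\wedge E_{B_2})\big)\in F\otimes L,\]
where $\tr$ is the trace map of Serre duality.

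Every $\cO_L$-valued datum is an $\cO_L$-linear combination of basic data: decompose each fibre into cosets of a small $J_g$-stable product lattice. If we allow coefficients in $L$, we may take $J$ as small as we wish. By the distribution relations, and descent along finite coverings, $\bz$ and $\per$ extend linearly to all test data once $p$ is inverted. They commute with translations, pullbacks and traces, as in \cite[\S8.2]{LSZa} and \cite[\S9.1]{LSZb}. In particular, for $T\in\TT$,
\begin{equation}\label{eq:equiv}
\bz(T\phi)=T\bz(\phi),\qquad \per(T\phi,\eta)=\per(\phi,T^t\eta).
\end{equation}

\subsection{Mapping to Galois cohomology}

Using \eqref{eq:e}, we define $z(\phi)=e\,\bz(\phi)\in H^1(F,\MM)[1/p]$. The group $H^1(F,\MM)$ is torsion-free, since $A[p]$ has no $G_F$-invariants. So an $\cO_L$-valued datum gives a well-defined class in $H^1(F,\MM)$. We also write $z(\phi)$ for the image in $H^1(F,M)$.

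\begin{proposition}\label{prop:loc}
Suppose $F/\QQ$ has $p$-power degree, and let $v\mid p$. Then $z(\phi)$ maps to zero in $H^1(F_v,M/M^+)$.
\end{proposition}

\begin{proof}
We may assume that $\phi$ is $\cO_L$-valued, and it suffices to treat each $M_n/M_n^+$. Since $\bar\alpha$ is non-trivial on $G_{F_v}$, the group $H^1(F_v,M_n/M_n^+)$ is torsion-free. So we may invert $p$.

The image of $\bz(\phi)$ in $H^4(Y_{n,F_v},L(3))$ is a linear combination of pushforwards of cup products of units. The same is true of $e\,\bz(\phi)$, since $e$ acts on this finite-dimensional space as an element of $\TT$. The \'etale regulator factors through syntomic cohomology, so the resulting Galois cohomology class lies in $H^1_{\mathrm g}$ \cite[Theorems A and B]{NN}. Finally, $H^1_{\mathrm g}$ vanishes for an unramified representation without invariants.
\end{proof}

\section{Norm relations}\label{s:norm}

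\subsection{Norm relations away from $p$}

Let $\ell\notin S$ be a prime with $\ell\equiv1\pmod p$. Let $\Delta$ be the maximal $p$-quotient of $\mathbf F_\ell^\times$, and let $K_\ell'$ be the kernel of $\nu:K_\ell=G(\Zl)\to\Delta$. The following is the analogue of the abstract norm relation of \cite{LSZb}; see \cite{CFL} for general results of this kind. Our proof uses the fixed-point argument of Treumann--Venkatesh \cite{TV}.

\begin{proposition}\label{prop:tame}
There is a $K_\ell'$-invariant $\Zp$-valued Schwartz function $\phi'_\ell$ on $\cX(\Ql)$ whose trace to level $K_\ell$ is $Q_\ell(1)\phi_\ell^\circ$.
\end{proposition}

\begin{proof}
Put $\cP=Q_\ell(1)$ and $f=\cP\phi^\circ_\ell$. For $x=(P_1,P_2,v)$, let $d$ be the order of the image in $\Delta$ of the stabiliser of $x$ in $K_\ell$. It suffices to show that $d$ divides $f(x)$. Indeed, $f$ is then a trace on a small $K_\ell$-stable neighbourhood of each point, and we can partition its support into such sets. We may assume $d>1$.

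Choose $\sigma=(\sigma_1,\sigma_2)\in\GL(P_1)\times\GL(P_2)$ of $p$-power order in this stabiliser, such that $\zeta=\nu(\sigma)$ has order $d$. We claim that we may take both $\sigma_i$ to have eigenvalues $1,\zeta$. This is automatic for those $i$ with $v_i\ne0$. Put $R_i=W_{\Zl}\cap P_i$. The lattice $W_{\Zl}$ is obtained by gluing $R_1$ and $R_2$ along an isomorphism
\[ R_1^\vee/R_1\cong R_2^\vee/R_2\cong(\ZZ/\ell^k)^2.\]
If $k\ge1$, then $\sigma_1$ and $\sigma_2$ have the same eigenvalues, so the claim holds unless $v=0$. If $k=0$ or $v=0$, we replace each $\sigma_i$ having $v_i=0$ by $\diag(1,\zeta)$, in bases compatible with the gluing. This proves the claim.

Let $\mu(a)$ act as $1$ and $a$ on the $1$- and $\zeta$-eigenspaces of $\sigma$. Then $\mu$ is $K_\ell$-conjugate to $\diag(1,1,a,a)$, it fixes $x$, and $\sigma=\mu(\zeta)$. Let $Z_\mu$ be its centraliser, and $N_\mu$ the unipotent radical of a parabolic with this Levi factor. The group $\langle\sigma\rangle$ has order $d$. It acts freely on the complement of $Z_\mu K_\ell/K_\ell$ in $G(\Ql)/K_\ell$, because a lattice fixed by a non-trivial power of $\sigma$ is the sum of its two eigenlattices. Hence
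\[ f(x)=\sum_{g\in G(\Ql)/K_\ell}\cP(g)\,\phi_\ell^\circ(g^{-1}x)\equiv\sum_{g\in Z_\mu/(Z_\mu\cap K_\ell)}\cP(g)\,\phi^\circ_\ell(g^{-1}x)\pmod d.\]
Likewise $\langle\sigma\rangle$ acts freely, by conjugation, on the non-trivial cosets in $N_\mu/(N_\mu\cap K_\ell)$. So $\cP|_{Z_\mu}$ is congruent modulo $d$ to the constant term of $\cP$.

By the Satake isomorphism, the constant term of $Q_\ell(X)$ has a root $\ell^j[\mu(\ell)]$ for some $j\in\ZZ$. As $\ell\equiv1\pmod d$, it follows that $\cP|_{Z_\mu}$ is a multiple of $1-[\mu(\ell)]$ modulo $d$. But $\mu(\ell)$ is central in $Z_\mu$ and fixes $x$, so the last sum vanishes modulo $d$.
\end{proof}

\subsection{Norm relations at $p$}

The following calculation is an instance of the open-orbit argument of \cite{Loe21}. Let $x_0=(W_1,W_2,e_1+e_2)$. The map
\[ (z,\gamma,b)\mapsto\bar n(z)\,m(\gamma)\,n\!\begin{pmatrix}0&b\\b&0\end{pmatrix}x_0 \]
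identifies $p^2\Sym_2(\Zp)\times\GL_2(\Zp)\times\Qp$ with an open subset of $\cX(\Qp)$, on which $v_1\wedge v_2\in\cC$. By the Iwahori factorisation this subset is $K_p$-stable, and $k\in K_p$ multiplies $b\bmod\Zp$ by $\nu(k)^{-1}$. For $t\ge0$, let $\phi_{p,t}$ be the characteristic function of the part where $b\in p^{-t}+\Zp$. It is invariant under $\{k\in K_p:\nu(k)\equiv1\bmod p^t\}$.

The element $\tau$ sends $(z,\gamma,b)$ to $(pz,\gamma,b/p)$. Its double coset has the representatives $\bar n(z)\tau$, with $z\in p^2\Sym_2(\Zp)$ taken modulo $p^3$. So $[\tau]\phi_{p,t}$ is the characteristic function of $b\in p^{-t-1}+p^{-1}\Zp$. Writing $\tr$ for the trace from one level to the previous one, we get
\begin{equation}\label{eq:wild}
\tr\phi_{p,t+1}=[\tau]\phi_{p,t}\quad(t\ge1),\qquad \tr\phi_{p,1}=([\tau]-1)\phi_{p,0}.
\end{equation}

\subsection{The Euler system}

Fix an $\cO_L$-valued datum $\phi_S$ at the primes in $S$. Let $m$ be a squarefree product of primes $\ell\notin S$ with $\ell\equiv1\pmod p$, and let $\QQ(m)$ be the maximal $p$-extension of $\QQ$ in $\QQ(\mu_m)$. Then
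\[ \phi_{m,t}=\phi_S\otimes\phi_{p,t}\otimes\bigotimes_{\ell\mid m}\phi'_\ell\otimes\bigotimes_{\ell\nmid mp,\ \ell\notin S}\phi^\circ_\ell \]
is a test datum over $\QQ(m)(\mu_{p^t})$. By \S\ref{ss:comp}, the operator $[\tau]$ acts on cohomology over this field as $U\sigma_p^{-1}$. So by \eqref{eq:wild}, the classes $(U\sigma_p^{-1})^{-t}z(\phi_{m,t})$ are norm-compatible for $t\ge1$.

Let $\mathcal F$ be the set of finite abelian $p$-extensions of $\QQ$ unramified at $S$. For $F\in\mathcal F$, let $m$ be the product of the primes other than $p$ which ramify in $F$. We define $c_F\in H^1(F,\MM)$ to be the norm to $F$ of the above class, for large $t$. Put $P_\ell(X)=X^4Q_\ell(1/X)$. Proposition \ref{prop:tame} and \eqref{eq:wild} give
\begin{equation}\label{eq:ES}
\operatorname{norm}_F^{F'}c_{F'}=\prod_\ell P_\ell(\sigma_\ell^{-1})\cdot c_F,\qquad c_\QQ=(1-U^{-1})\,z(\phi_{1,0}),
\end{equation}
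where the product is over the primes $\ell\ne p$ ramified in $F'$ but not in $F$. Note that $\theta(P_\ell)=\det(1-X\Frob_\ell\mid V)$, which is the Euler factor used in \cite{MR}.

\section{Zeta-integral computations}\label{s:zeta}

\subsection{The zeta integral}

Let $\chi$ be an odd Dirichlet character. Let $\varphi\in\pi$ be factorisable, and let $\Psi_1,\Psi_2$ be factorisable Schwartz functions on $\mathbf A^2$, equal to the weight one Gaussian at $\infty$. Form the Godement--Siegel Eisenstein series of $\Psi_1$ and $\Psi_2$, with parameter $\frac s2+\frac14$ and central characters $\chi$ and $\chi^{-1}$. Let $I(s)$ be the integral of their product against $\varphi$ over $Z_G(\mathbf A)H(\QQ)\backslash H(\mathbf A)$. We use the following known facts.

\begin{enumerate}[(Z1)]
\item Up to a non-zero constant, $I(s)=L(\Pi\otimes\chi,\frac12)\prod_vZ_v(s)$, where
\[ Z_v(s)=\int_{(N_H\backslash H)(\QQ_v)}\mathcal B_v(h\varphi_v)\,\Psi_{1,v}((0,1)h_1)\,\Psi_{2,v}((0,1)h_2)\,|\nu(h)|^{s+1/2}\,dh.\]
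Here $N_H$ is the upper unipotent subgroup of $H$, and $\mathcal B_v$ is a non-zero split Bessel functional with character $(\chi_v,\chi_v^{-1})$. See \cite{PS} and \cite[\S\S8, 10]{LPSZ}.
\item For finite $v$, the $Z_v(s)$ span the fractional ideal generated by $L(\Pi_v,s)$; see \cite[\S4]{Loe20}. For unramified data, $\mathcal B_v(\varphi_v)=1$ and $Z_v(s)=L(\Pi_v,s)$.
\item Take $\varphi_\infty$ to be the vector of weight $(-1,-1)$ in the minimal type of $\pi_\infty$. Then $Z_\infty(\frac12)\ne0$. This follows from Moriyama's formula \cite{Mor}; see \cite[\S8]{LPSZ}, and \cite[\S3.3]{LZ21} for limits of discrete series.
\item There is an equivariant embedding $\varphi_{\mathrm f}\mapsto\eta_\varphi$ of $\pi_{\mathrm f}\otimes|\nu|^{-1}$ into $\varinjlim H^2(X(K'),\oc)\otimes\CC$. The Serre pairing of $\iota_1^*\eta_\varphi$ with a holomorphic form of weight $(1,1)$ on $H$ is a non-zero constant times the integral of that form against $\varphi_{\mathrm f}\otimes\varphi_\infty$. See \cite{Har} and \cite{LPSZ}.
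\end{enumerate}

The references for (Z4) use toroidal compactifications. These give the same cohomology groups, since the higher direct images of the boundary ideal vanish on $X(K')$.

\subsection{A non-zero period}

\begin{proposition}\label{prop:per}
Suppose $L(A,1)\ne0$. Then $S$, $K_S$, $L$, $\phi_S$ and $\eta\in H^2(X,\oc)\otimes L$ can be chosen so that $T^t\eta=\theta(T)\eta$ for all $T\in\TT$, and $\per(\phi_{1,0},\eta)\ne0$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1]{RY}, there is an odd $\chi$ of conductor prime to $p$ with $L(\Pi\otimes\chi,\frac12)\ne0$. Take $S$ to contain the primes dividing this conductor, and take $c$ prime to it. Use unramified data at $c$ and outside $S\cup\{p\}$. By (Z2), we can choose data at the other $v\in S$ such that $Z_v(s)/L(\Pi_v,s)$ is non-zero at $s=\frac12$. We may take the $\Psi_{i,v}$ to be eigenvectors for $\ZZ_v^\times$. Take $K_S$ small enough to fix these data, and let $\phi_S$ be supported over the $K_S$-orbit of the identity coset, with fibre $\Psi_{1,S}\otimes\Psi_{2,S}$.

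Here we identify $W_i$ with row vectors by means of the symplectic form, so that $e_i$ becomes $(0,1)$. Then $\phi_{p,0}$ corresponds to $\Psi_{i,p}=\ch(p^2\Zp\times\Zp^\times)$. The Eisenstein series in $\per(\phi_{1,0},\eta_\varphi)$ agree with those in $I(\frac12)$, up to non-zero constants which include the factors $c^2-c\chi(c)^{\pm1}$ \cite[\S3]{Kato}. So it remains to choose $\varphi_p$.

Let $a_1=p^{-1/2}\alpha,a_2,a_3,a_4$ be the Satake parameters of $\pi_p$, and put
\[ u=p^{-3/2}\sum_{b\bmod p}n(b)\diag(p,p,1,1).\]
Then $U^t=p^{1/2}u$ on $\pi_p\otimes|\nu|^{-1}$. For $K_p$-invariant $\varphi_p$, the Iwasawa decomposition shows that $Z_p(s)$ is a positive constant times $\sum_{n\ge0}\mathcal B_p(u^n\varphi_p)p^{-ns}$. For the spherical vector $\varphi^\circ$, the unramified formula in (Z2) amounts to
\[ \sum_{n\ge0}\mathcal B_p(u^n\varphi^\circ)X^n=\frac{(1-\chi(p)p^{-1/2}X)(1-\chi(p)^{-1}p^{-1/2}X)}{\prod_i(1-a_iX)}.\]
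Take $\varphi_p=\prod_{i=2}^4(u-a_i)\varphi^\circ$, so that $u\varphi_p=a_1\varphi_p$. Multiplying the last formula by $\prod_{i\ge2}(1-a_iX)$ and comparing coefficients of $X^3$, we find
\[ \mathcal B_p(\varphi_p)=a_1^3\big(1-\chi(p)\alpha^{-1}\big)\big(1-\chi(p)^{-1}\alpha^{-1}\big).\]
This is non-zero, because $\alpha$ has complex absolute value $p^{1/2}$. So $Z_p(\frac12)$, which is a positive multiple of $\mathcal B_p(\varphi_p)/(1-\alpha/p)$, is non-zero.
\end{proof}

\section{The explicit reciprocity law}\label{s:erl}

\subsection{Where we are going}

For $k/\Qp$ finite, Tate showed that $H^1(k,\Cp)=k\cdot\log\cyc$. Our goal is the following.

\begin{theorem}[Theorem C]\label{thm:erl}
Let $\eta\in H^2(X,\oc)\otimes L$ satisfy $T^t\eta=\theta(T)\eta$ for all $T\in\TT$. There is a $G_{\Qp}$-equivariant $L$-linear map $\Phi_\eta:M\to\Cp\otimes_{\Qp}L$ such that, for every $F$ and every test datum $\phi$ over $F$,
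\[ \Phi_\eta(\loc_pz(\phi))=\per(\phi,\eta)\cdot\log\cyc\quad\text{in }H^1(F\otimes\Qp,\Cp\otimes L).\]
\end{theorem}

We shall lift $\eta$ to a degree $3$ class $\tilde\eta$, with coefficients in functions on $\cC$. We then show that the restriction of $\tilde\eta$ to each translate of $X_H$ is $\log\cyc$ times an explicit class of degree $2$. In this section varieties are regarded as adic spaces over $\Qp$, and we omit the tensor factor $L$. Signs $\pm$ depend only on conventions.

\subsection{Sheaves and pairings}

Let $j:Y\hookrightarrow X$ be the inclusion. Let $\mathsf B$ be a Banach representation of the fundamental group of $Y$, with a stable unit ball $\mathsf B^\circ$ such that each $\mathsf B^\circ/p^n$ is a discrete module. On the v-site of $X$ we put
\[ \ul{\mathsf B}=\Big(\varprojlim_nj_!(\mathsf B^\circ/p^n)\otimes\cO^+/p^n\Big)[1/p].\]
This is exact in $\mathsf B$. Its sections are locally the bounded sections of $\mathsf B\mathbin{\hat\otimes}\cO$ over the interior which tend to zero at the boundary. In particular, sections of $\oc$ are sections of $\ul{\Qp}\otimes\omega$. We use the same notation at other levels and for $H$.

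For a profinite set $Z$, write $C(Z)$ for the space of continuous functions on $Z$. Let $C_i\subset C(\cC)$ be the subspace of functions homogeneous of degree $i$.

Recall the primitive comparison theorem (\cite[Theorem 3.13]{Sch13}; see \cite{Zav} for the v-topology). For a constructible $\ZZ/p^n$-sheaf $\mathcal G$ on a proper variety over $\Cp$, it says that $H^i(\mathcal G)\otimes\cO_{\Cp}\to H^i(\mathcal G\otimes\cO^+/p^n)$ is an almost isomorphism. It extends to filtered colimits of such sheaves. So cup product and the trace map on $H^6_c$, applied modulo each $p^n$, define a pairing
\[ \langle\ ,\ \rangle:H^4(Y_k,\DD(3))\times H^3(X,\ul{C_{-1}})\longrightarrow H^1(k,\Cp).\]
In the same way, a class $x\in H^3(X,\ul{C_{-1}})$ defines a continuous $G_{\Qp}$-equivariant map $\Phi_x:H^3(Y_{\Qb},\DD(3))\to\Cp$. By homogeneity, its restriction to $\MM$ factors through $M$. These constructions have the following properties.
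\begin{enumerate}[(P1)]
\item The pairing is continuous in the first variable. Indeed, a multiple of $x$ is integral, and its reduction modulo $p^n$ has coefficients in a finite submodule of $C_{-1}^\circ/p^n$.
\item For $y\in eH^4(Y_k,\DD(3))=H^1(k,\MM)$, we have $\langle y,x\rangle=\pm\Phi_x(y)$. This is the multiplicativity of the Hochschild--Serre spectral sequence.
\item The projection formula $\langle\iota_{g*}y,x\rangle=\langle y,\iota_g^*x\rangle$ holds, with the analogous pairing for $H$ on the right. This follows from the \'etale projection formula, as the comparison map is functorial.
\end{enumerate}

Let $X_\infty\to X$ be the perfectoid minimal compactification with infinite level at $p$. Over its interior we have the Hodge--Tate sequence
\[ 0\to\operatorname{Lie}\cA(1)\to W\otimes\cO\to\omega_{\cA^\vee}\to0.\]
By \cite[Theorem III.3.18]{Sch15}, the kernel defines an equivariant map $\pi_{\HT}$ from $X_\infty$ to the variety of Lagrangian planes in $W$. Moreover, the second exterior power of the quotient map extends to an equivariant map
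\[ \HT:\textstyle\bigwedge^2W\otimes\cO\to\omega \]
on $X_\infty$. Over a Lagrangian $x$, this map is $w\mapsto w\wedge x$. On modular curves, we write $\HT$ for the quotient map $\Qp^2\otimes\cO\to\omega$.

\subsection{Eisenstein series of weight one}

For a smooth rigid space over $\Cp$, let $r$ be the projection from the v-site to the \'etale site. Then $R^ir_*\cO(i)=\Omega^i$, compatibly with cup products, and the Kummer class of a unit $g$ maps to $\dlog g$ \cite[Proposition 3.23, Lemma 3.24]{Sch13}.

Let $B$ be a box. The class $\cE_B$ defines an extension of $C(B_p)$ by $\Qp(1)$. On the open modular curve over $\Cp$ it therefore gives an $\cO$-linear connecting map
\[ \epsilon_B:r_*\ul{C(B_p)}\longrightarrow\Omega^1.\]
Let $Y^B$ be the open locus where $\HT(v)\ne0$ for all $v\in B_p$. Over $Y^B$, the function $v\mapsto\HT(v)^{-1}$ is a section of $\ul{C(B_p)}\otimes\omega^{-1}$. Integrating a measure against a power of $\HT$ is the Eichler--Shimura map of \cite{AIS,CHJ}.

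\begin{lemma}\label{lem:eis}
On $Y^B$ we have $\epsilon_B(\HT^{-1})=\pm E_B$.
\end{lemma}

\begin{proof}
By equivariance, we may assume that $B$ is a coset of $\widehat\ZZ^2$ and that the level is principal and divisible by a large power of $p$. The image of $B_p$ in $\mathbf P^1(\Qp)$ is a proper compact open subset. The preimage of $\mathbf P^1(\Qp)$ under $\pi_{\HT}$ is the closure of the ordinary locus \cite[\S III.3]{Sch15}. So, within each geometric component of the curve, $Y^B$ is the tube of a non-empty union of Igusa curves in the Katz--Mazur model, with the cusps removed. These curves meet at every supersingular point, and the special fibre is reduced \cite[\S\S13.7--13.8]{KM}, so the tube is connected. It therefore suffices to prove the identity on a small circle around a cusp of the tube.

There the universal curve is $\mathbf G_m/q^{\ZZ}$, with coordinate $u$. Its adelic Tate module has a constant quotient $a:\Af^2\to\Af$, and $\HT(v)=\pm a(v)\,du/u$. We have $a(B)=a_0+\widehat\ZZ$ with $a_0\in\QQ$, and $a_0\notin\Zp$ because $a$ does not vanish on $B_p$.

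Fix $t\ge1$. For $a_i=a_0+i$ with $0\le i<p^t$, let $B^{(i)}\subset B$ be the preimage of $a_i+p^t\widehat\ZZ$. Then $g_{B^{(i)}}={}_c\theta(q^{p^t};q^{a_i}\zeta)$ for a root of unity $\zeta$, where
\[ {}_c\theta(Q;u)=Q^{\frac{c^2-1}{12}}(-u)^{\frac{c-c^2}2}\,\frac{\gamma(u)^{c^2}}{\gamma(u^c)},\qquad\gamma(u)=\prod_{n\ge0}(1-Q^nu)\prod_{n\ge1}(1-Q^nu^{-1}).\]
By the chain rule,
\[ q\tfrac{d}{dq}\log g_{B^{(i)}}=\Big(a_i\,u\tfrac{\partial}{\partial u}\log{}_c\theta+p^t\,Q\tfrac{\partial}{\partial Q}\log{}_c\theta\Big)(q^{p^t};q^{a_i}\zeta).\]
The first term is $a_iE_{B^{(i)}}$, expressed in the basis $du/u$. The second has absolute value at most $|p^t|$, since $ca_i\notin\ZZ$ and so no monomial in the product has absolute value $1$. Dividing by $a_i$, and using the distribution relation for $E_B$, we get
\[ \sum_ia_i^{-1}\dlog g_{B^{(i)}}=\big(E_B+O(p^t)\big)\frac{dq}q.\]
The left side is $\epsilon_B$ of a step function congruent to $1/a$ modulo $p^t$. On our circle the image of $H^1(\cO^+(1))$ in $\Omega^1$ is bounded, by the usual computation in the Kummer tower. So $\epsilon_B$ is continuous, and we conclude by letting $t\to\infty$.
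\end{proof}

\subsection{A covering of the flag variety}

Let $y_0,y_1,p^{-1}y_2,y_3$ be the linear forms on $\bigwedge^2W$ giving the coefficients of $e_1\wedge e_2$, $e_1\wedge f_2$, $f_1\wedge e_2$, $f_1\wedge f_2$ respectively. The factor $p$ in $y_2$ is essential. On Lagrangians these forms have no common zero, so the four sets
\[ \cU_i=\pi_{\HT}^{-1}\{\,|y_j|\le|y_i|\text{ for all }j\,\} \]
cover $X_\infty$. Each is a rational subset of a translate of one of the affinoids of \cite[Theorem III.3.18]{Sch15}. So the $\cU_i$ and their intersections $\cU_I$ are affinoid perfectoid, they come from affinoids at all sufficiently deep finite levels, and finite-level functions are dense in their coordinate rings.

\begin{lemma}\label{lem:cover}\
\begin{enumerate}[(i)]
\item On $\cU_3$, the section $\HT(w)$ is invertible for every $w\in\cC$.
\item No Lagrangian in $\pi_{\HT}(\cU_{012})$ contains a non-zero vector of $W_{\Qp}$.
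\item $\cU_{012}$ does not meet the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\cU_3$ the Lagrangian is $n(b)(f_1\wedge f_2)$, with coordinates $(\det b,b_{11},pb_{22},1)$. So the entries of $b$ have absolute value at most $|p|^{-1}$. Its wedge product with $w_z$ is $\det(1-zb)$, which is a unit when $z\equiv0\pmod{p^2}$.

(ii) On $\cU_{012}$ the Lagrangian is the graph of a symmetric matrix $z$, with coordinates $(1,z_{22},pz_{11},\det z)$. Hence $|z_{22}|=1$, $|z_{11}|=|p|^{-1}$ and $|\det z|\le1$, which forces $|z_{12}|=|p|^{-1/2}$. Let $u\in\Zp^2$ be primitive. If $u_1$ is a unit, the second entry of $zu$ has absolute value $|p|^{-1/2}$. Otherwise the first entry does. So $zu\notin\Qp^2$.

(iii) An open set meeting the boundary contains a point over a classical point where $\cA$ has bad semistable reduction. There the Tate module of the toric part lies in the Hodge--Tate Lagrangian, contrary to (ii).
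\end{proof}

\subsection{Lifting the coherent class}

Let $Z$ be a profinite set on which a compact subgroup of $G(\Qp)$ acts. Put
\[ \widetilde C(Z)=C(Z)\oplus\Qp\bt,\qquad k\cdot\bt=\bt+\log\nu(k).\]
The subrepresentation $\Qp\oplus\Qp\bt$ gives an extension of local systems whose class is $\log\cyc$. Let $C'\subset\widetilde C(\cC)$ consist of the $f+a\bt$ such that $f(uw)=f(w)+a\log u$ for all $u\in\Zp^\times$. It is an extension of $\Qp$ by $C_0$.

At each point, $w\mapsto\HT(w)$ is non-zero on a dense subset of $\cC$. So multiplication by it is injective, and we define $\cQ$ by the exact sequence
\begin{equation}\label{eq:Q}
0\longrightarrow\ul{C_{-1}}\xrightarrow{\ \HT\ }\ul{C'}\otimes\omega\longrightarrow\cQ\longrightarrow0.
\end{equation}
Taking the coefficient of $\bt$ gives a map $\cQ\to\ul{\Qp}\otimes\omega$. By Lemma \ref{lem:cover}(i), this map is an isomorphism over $\cU_3$.

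\begin{lemma}\label{lem:log}
At a sufficiently deep finite level, the map $\cQ\to\omega$ has an $\cO$-linear section over $\cU_{012}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cover}(iii), we are working in the interior. Let $\mathcal V\subset(\bigwedge^2W)^\vee\otimes\nu\otimes\cO$ be the subsheaf of linear forms which kill the Hodge--Tate Lagrangian. The Hodge--Tate sequence gives an exact sequence
\[ 0\longrightarrow\omega^{-1}(1)\xrightarrow{\ \HT\ }\mathcal V\longrightarrow\mathcal N\longrightarrow0,\qquad\mathcal N=(\operatorname{Lie}\cA\otimes\omega_{\cA^\vee})^\vee.\]
The point is that $\mathcal N$ carries no Tate twist, so it is a vector bundle defined at finite level.

Over a Lagrangian $x$, consider the linear form $\mu_0=y_0-\frac{y_0(x)}{y_1(x)}\,y_1$. This is a section of $\mathcal V$ over $\cU_{012}$ at infinite level, and $\mu_0/y_0\equiv1\pmod{p^2}$ on $\cC$. The map $\mathcal V(\cU_{012})\to\mathcal N(\cU_{012})$ is an open surjection, and finite-level sections are dense in its target. So there is a $\mu\in\mathcal V(\cU_{012})$, with $\mu/y_0\equiv1\pmod p$ on $\cC$, whose image in $\mathcal N$ is fixed by an open subgroup $K_p'$. Put
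\[ \lambda=\log y_0+\log(\mu/y_0)+\bt\ \in\ \ul{C'}(\cU_{012}).\]

For $k\in K_p'$ we have $k\mu=\mu+a(k)\HT$, with $a(k)\in\omega^{-1}(\cU_{012})$ continuous in $k$. The twist by $\nu$ in the action on $\mu$ matches the action on $\bt$, so $k\lambda-\lambda=\log(k\mu/\mu)$. After shrinking $K_p'$ we may assume that $a(k)\HT/\mu\equiv0\pmod p$. Then
\[ k\lambda-\lambda=\HT\cdot\frac{a(k)}{\mu}\sum_{i\ge0}\frac1{i+1}\Big(-\frac{a(k)\HT}{\mu}\Big)^i.\]
The right side is $\HT$ times a section of $\ul{C_{-1}}\otimes\omega^{-1}$, depending continuously on $k$. So the image of $\lambda$ in $\cQ\otimes\omega^{-1}$ descends to level $K'_p$. Its coefficient of $\bt$ is $1$.
\end{proof}

Fix a normal open subgroup $K'\subset K$, differing from $K$ only at $p$, over which the covering and this section are defined. As the covering is affinoid, the pullback of $\eta$ to $X(K')$ is represented by an alternating \v{C}ech cocycle
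\[ (\eta_I)=(\eta_{012},\eta_{013},\eta_{023},\eta_{123}) \]
with values in $\oc$. The last three entries are defined on subsets of $\cU_3$, so they lift uniquely to $\cQ$. We lift the first entry using Lemma \ref{lem:log}. The resulting cochain $\hat\eta$ is a cocycle, because the only condition to check is on $\cU_{0123}\subset\cU_3$.

\begin{definition}
Let $\tilde\eta\in H^3(X(K'),\ul{C_{-1}})$ be the image of the class of $\hat\eta$ under the connecting map of \eqref{eq:Q}.
\end{definition}

\subsection{Restriction to $H$}

Let $(g,B_1,B_2,J)$ define a basic datum $\phi$ over $F$, with $J$ a principal congruence subgroup contained in $g^{-1}K'g$. Write $X_H=X_H(J)$ and $\iota=\iota_g:X_H\to X(K')$. Put $Z=B_{1,p}\times B_{2,p}$, which we map to $\cC$ by $(v_1,v_2)\mapsto g_p(v_1\wedge v_2)$. Over the interior of $X_H$, the pullback of $\HT$ to $Z$ is
\begin{equation}\label{eq:prod}
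\HT(v_1,v_2)=\HT_1(v_1)\,\HT_2(v_2),
\end{equation}
where $\HT_i$ is the Hodge--Tate map of the $i$-th elliptic curve.

Let $X_H^\circ$ be the preimage in $X_H$ of the union of the four triple intersections. On $X_H^\circ$, the section $\HT(v_1,v_2)$ is invertible for every point of $Z$. Over $\cU_3$ this is Lemma \ref{lem:cover}(i). Over $\cU_{012}$ it follows from \eqref{eq:prod} and Lemma \ref{lem:cover}(ii), since $\HT_i(v_i)=0$ would place the rational vector $g_pv_i$ in the Lagrangian. Hence $(\iota^*\eta_I/\HT)$ is a \v{C}ech cocycle, and it defines a class
\[ [\eta/\HT]\in H^2(X_H,\ul{C(Z)}).\]

\begin{proposition}\label{prop:res}
The image of $\iota^*\tilde\eta$ in $H^3(X_H,\ul{C(Z)})$ is $\pm\log\cyc\cup[\eta/\HT]$.
\end{proposition}

\begin{proof}
By \eqref{eq:prod}, multiplication by $\HT$ is injective on $\ul{C(Z)}$. So the pullback of \eqref{eq:Q} maps to an exact sequence
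\[ 0\longrightarrow\ul{C(Z)}\xrightarrow{\ \HT\ }\ul{\widetilde C(Z)}\otimes\omega\longrightarrow\cQ_H\longrightarrow0.\]
Let $\omega_\circ$ be the extension by zero of the restriction of $\ul{\Qp}\otimes\omega$ to $X_H^\circ$. The same sequence also receives a map from
\[ 0\longrightarrow\omega_\circ\longrightarrow(\Qp\oplus\Qp\bt)\otimes\omega_\circ\longrightarrow\omega_\circ\longrightarrow0.\]
This map is division by $\HT$ on the left, and the inclusion of constant functions in the middle.

We can view $(\iota^*\eta_I)$ as a cocycle with values in $\omega_\circ$. Over $X_H^\circ$, a section of $\cQ_H$ is determined by its coefficient of $\bt$. So this cocycle and $\iota^*\hat\eta$ have the same image in $\cQ_H$. The connecting map of the last sequence is cup product with $\pm\log\cyc$, and the result follows from the naturality of connecting maps.
\end{proof}

\begin{proposition}\label{prop:pair}
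For each place of $F$ above $p$, we have
\[ \big\langle\iota_*(\cE_{B_1}\cup\cE_{B_2}),\tilde\eta\big\rangle=\pm\per(\phi,\eta)\log\cyc.\]
\end{proposition}

\begin{proof}
By (P3) and Proposition \ref{prop:res}, the left side is $\pm\log\cyc$ times the trace of
\[ (\cE_{B_1}\cup\cE_{B_2})\cup[\eta/\HT]\ \in\ H^4(X_{H,\Cp},\cO(2))=H^2(X_{H,\Cp},\Omega^2).\]
Under this identification the \'etale and coherent traces agree up to sign. Indeed, each component is a product of curves, and on a curve this is the compatibility of Kummer theory with $\dlog$, applied to the class of a line bundle.

Cup product with $\cE_{B_1}\cup\cE_{B_2}$ is a morphism $\ul{C(Z)}\to\cO(2)[2]$ in the derived category. It induces an $\cO$-linear map of sheaves
\[ \epsilon:r_*\ul{C(Z)}\longrightarrow Rr_*\cO(2)[2]\longrightarrow R^2r_*\cO(2)=\Omega^2.\]
So our class is represented by the \v{C}ech cocycle $\epsilon(\iota^*\eta_I/\HT)$. Away from the boundary, \eqref{eq:prod} and Lemma \ref{lem:eis} give
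\[ \epsilon(\iota^*\eta_I/\HT)=\pm\iota^*\eta_I\cdot\epsilon_{B_1}(\HT_1^{-1})\wedge\epsilon_{B_2}(\HT_2^{-1})=\pm\iota^*\eta_I\cdot E_{B_1}\wedge E_{B_2}.\]
The two outer terms are holomorphic $2$-forms, so they also agree along the boundary. The last cocycle represents the class whose trace is $\per(\phi,\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erl}]
For $y\in H^4(Y_k,\DD(3))$, let $\{y\}$ be $[K:K']^{-1}$ times the pairing of $\tilde\eta$ with the pullback of $y$ to $Y(K')$. Define $\Phi_\eta$ from $\Phi_{\tilde\eta}$ in the same way.

For a basic datum as above, the pullback of $\bz(\phi)$ is the sum of the pushforwards along $\iota_{\kappa g}$, for $\kappa\in K'\backslash K$. Since $\cC$ is $K_p$-stable, Proposition \ref{prop:pair} applies to each term, and each term gives the same period. By linearity, $\{\bz(\phi)\}=\pm\per(\phi,\eta)\log\cyc$ for every test datum.

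Apply this to $T_n\phi$, with $T_n$ as in \eqref{eq:e}. By \eqref{eq:equiv},
\[ \{T_n\bz(\phi)\}=\pm\theta(T_n)\per(\phi,\eta)\log\cyc.\]
Now let $n\to\infty$, and use (P1) and (P2). We absorb the sign into $\Phi_\eta$.
\end{proof}

\section{Bounding the Selmer group}\label{s:sel}

\subsection{Euler systems with local conditions}

Let $\xi$ be a character of $\Gal(F/\QQ)$ for some $F\in\mathcal F$, enlarging $L$ to contain its values. Let $?$ denote either $+$ or $++$. We write $\Sel_?(V\otimes\xi)$ for the subspace of $H^1(\QQ,V\otimes\xi)$ whose localisation at $p$ comes from $V^?\otimes\xi$. We write $\Sel_?^*(V\otimes\xi)$ for the Selmer group of the Tate dual, with the orthogonal local condition. There is no condition away from $p$, since the local cohomology vanishes there.

By an \emph{Euler system of type $?$} for $V\otimes\xi$ we mean an Euler system in the sense of \cite[\S3.2]{MR}, for some lattice and some finite set of bad primes, all of whose classes come from $V^?\otimes\xi$ at the primes above $p$.

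\begin{theorem}[Mazur--Rubin]\label{thm:mr}
If there is an Euler system of type $?$ for $V\otimes\xi$ whose class over $\QQ$ is non-zero, then $\Sel_?^*(V\otimes\xi)=0$.
\end{theorem}

\begin{proof}
This is \cite[Theorems 3.2.4 and 5.2.2]{MR}, with the local condition at $p$ modified as in \cite[\S12]{KLZ}. We check the hypotheses, for a lattice $T$. The residual representation is absolutely irreducible and $p\ge5$. The image of $G_{\QQ^{\mathrm{ab}}}$ contains $-1$, which gives their (H.3). It also contains $\big(\big(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\big),-1\big)$, whose coinvariants are free of rank one, which gives (H.2). No Frobenius eigenvalue is a root of unity.

At $p$, no residual constituent is trivial or cyclotomic. So for each ideal $I$ of $\cO_L$, restriction to a $p$-extension is injective on $H^1(\Qp,(T/T^?)/I)$. Also $H^1(\Qp,T^?)$ surjects onto $H^1(\Qp,T^?/I)$. Hence the Kolyvagin derivative classes satisfy the modified local condition. That condition is cartesian, because $H^1(\Qp,T/T^?)$ is torsion-free.
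\end{proof}

\begin{corollary}\label{cor:zero}
Every Euler system of type $++$ for $V$ is zero.
\end{corollary}

\begin{proof}
Suppose not. Then some class has a non-zero component at a character $\xi^{-1}$. By the norm relations, we may assume that it is the class over the field cut out by $\xi$. Twisting \cite[\S2.4]{Rub} gives an Euler system of type $++$ for $V\otimes\xi$ with non-zero class over $\QQ$. So $\Sel_{++}(V\otimes\xi)\ne0$, while $\Sel^*_{++}(V\otimes\xi)=0$ by Theorem \ref{thm:mr}. But by the Poitou--Tate formula, the dimensions of these two spaces differ by
\[ \dim H^1(\Qp,V^{++}\otimes\xi)-\dim H^0(\mathbf R,V\otimes\xi)=2-2=0.\qedhere\]
\end{proof}

\subsection{An Euler system for $V$}

Suppose now that $L(A,1)\ne0$. Choose data as in Proposition \ref{prop:per}, and let $\Phi=\Phi_\eta$. We do not know that $\Phi$ is a Hecke eigenvector. However, Theorem \ref{thm:erl} shows that it behaves like one on the Euler system, and this is enough.

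\begin{proposition}\label{prop:quot}
There is an Euler system of type $+$ for $V$ whose class over $\QQ$ has non-zero image in $H^1(\Qp,V^+/V^{++})$.
\end{proposition}

\begin{proof}
Regard the $c_F$ as classes with values in $M$. On this finite-dimensional space $U^{-1}$ is a polynomial in $U$, so each $c_F$ has the form $z(\phi)$. Hence Theorem \ref{thm:erl} and \eqref{eq:equiv} give
\begin{equation}\label{eq:eig}
\Phi(\loc_pTc_F)=\theta(T)\,\Phi(\loc_pc_F)\qquad(T\in\TT,\ F\in\mathcal F).
\end{equation}
By \eqref{eq:ES}, we also have
\begin{equation}\label{eq:nz}
\Phi(\loc_pc_\QQ)=(1-\alpha^{-1})\per(\phi_{1,0},\eta)\log\cyc\ne0.
\end{equation}
We replace the $c_F$ by their projections to the generalised $\theta$-eigenspace $M_\theta$. The projector lies in $\TT\otimes L$, so both formulae remain valid.

By Proposition \ref{prop:M}(ii), $M_\theta$ is a successive extension of copies of $V$. So $H^1(F,N)$ injects into $H^1(F,M_\theta)$ for every submodule $N$. Choose a \emph{minimal} $\TT[G_\QQ]$-stable subspace $N\subset M_\theta$ such that $c_F\in H^1(F,N)$ for all $F\in\mathcal F$.

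Let $M^\circ$ be the image of $\MM$ in $M_\theta$. The $c_F$ come from the lattice $N\cap M^\circ$, because $H^1(F,M^\circ/(N\cap M^\circ))$ is torsion-free. By Proposition \ref{prop:loc}, and since $\bar\alpha$ is non-trivial on each $G_{F_v}$, their localisations at $p$ lift uniquely to $N^+$. So by \eqref{eq:ES}, any $\TT[G_\QQ]$-linear map $q:N\to V$ gives an Euler system $(q(c_F))$ of type $+$. If $q\ne0$ then this system is non-zero, since otherwise $\ker q$ would contradict the minimality of $N$.

For a subquotient $N'$ of $M_\theta$, put
\[ \cH(N')=H^1(\Qp,N'^+\otimes_{\Qp}\Cp).\]
By the theorems of Tate and Sen, this is finite-dimensional and right exact in $N'$, and the same cohomology over $F\otimes\Qp$ is $F\otimes\cH(N')$. The space $\cH(V)$ is one-dimensional, and comes from $V^+/V^{++}$. For this unramified character, the map
\[ H^1(F_v,V^+/V^{++})\to H^1\big(F_v,(V^+/V^{++})\otimes\Cp\big) \]
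is the dual exponential. It is injective, because $\beta$ is not a root of unity. So a local class for $V^+$ has zero image in $F\otimes\cH(V)$ exactly when it comes from $V^{++}$.

Let $\cH_0\subset\cH(N)$ be the smallest $\TT$-stable subspace such that the image of each $c_F$ lies in $F\otimes\cH_0$. We claim that $\cH_0=\cH(N)$. Since $N/\fp N$ is a sum of copies of $V$, right exactness shows that $q\mapsto\cH(q)$ is an isomorphism
\begin{equation}\label{eq:dual}
\Hom_{\TT[G_\QQ]}(N,V)\cong\Hom_L\big(\cH(N)/\fp\cH(N),\,\cH(V)\big).
\end{equation}
If the claim fails, Nakayama's lemma gives a $q\ne0$ such that $\cH(q)$ kills $\cH_0$. Then $(q(c_F))$ is a non-zero Euler system of type $++$, contradicting Corollary \ref{cor:zero}. This proves the claim.

The map $\Phi$ induces a linear form $\cH(N)\to H^1(\Qp,\Cp\otimes L)\cong L$. By \eqref{eq:eig} it kills $\fp\cH_0=\fp\cH(N)$. So by \eqref{eq:dual} it is proportional to $\cH(q)$ for some $q$. By \eqref{eq:nz}, the Euler system $(q(c_F))$ has the required property.
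\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Poitou--Tate duality gives an exact sequence
\[ \Sel_+(V)\longrightarrow H^1(\Qp,V^+/V^{++})\longrightarrow\Sel^*_{++}(V)^\vee\longrightarrow\Sel_+^*(V)^\vee.\]
The second term is one-dimensional, so the first map is surjective by Proposition \ref{prop:quot}. The last term is zero, by the same proposition and Theorem \ref{thm:mr}. Hence $\Sel^*_{++}(V)=0$.

Finally, $V^*(1)\cong V$, and $H^1(\Qp,V^{++})=H^1_{\mathrm f}(\Qp,V)$ is its own orthogonal complement. So $\Sel_{++}^*(V)=H^1_{\mathrm f}(\QQ,V)$.
\end{proof}

Together with Lemma \ref{lem:dens}, this proves Theorems A and B.

\subsection{Concluding remarks}

\begin{remark}
The argument does not control the valuation of $\Phi_\eta$ or the index of the lattice $q(N\cap M^\circ)$. So it gives no information on the leading-term formula in the Birch--Swinnerton-Dyer conjecture.
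\end{remark}

\begin{remark}
We expect the construction of Section \ref{s:erl} to apply to the Euler system of \cite{LSZb}, with $\mathbf P^2$ as the flag variety and a coherent class of degree one. This should give the analogue of Theorem A for Jacobians of modular Picard curves. We have not carried this out here.
\end{remark}

\end{document}
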